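# Macdonald–Mehta formula for complex reflection groups

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper carries the Macdonald–Mehta formula over to all finite complex reflection groups, with arbitrary parameters and with coefficients in any irreducible representation. As an application we prove that the Knizhnik–Zamolodchikov (KZ) functor preserves signatures of Hermitian forms for all these groups. In particular, it sends every unitary simple module in category $\mathcal O$ of a rational Cherednik algebra to a unitary module of the Hecke algebra, or to zero.

For a real reflection group, the Macdonald–Mehta integral is the Gaussian average of a power of the discriminant. Its value was conjectured in [M] and established by Opdam [O1, O2], with computer help from Garvan in exceptional cases. Etingof [E1] gave a uniform proof for equal parameters. The integral normalizes Dunkl's integral formula for the contravariant form [D1], which is the main tool in the study of supports in [E2] and is applied to unitarity in [ES]. Shelley-Abrahamson [S], extending examples of Dunkl [D2], constructed a matrix weight for every standard module. He deduced that the KZ functor preserves signatures for finite Coxeter groups.

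These arguments need a real form of the reflection representation to integrate over, and an invariant quadratic form to build the Gaussian from. A complex group has in general neither. Some consequences have been recovered by other means. Griffeth and Juteau [GJ] found the support of the simple spherical module using the Dunkl kernel and Schur elements. Chlouveraki, Gordon and Griffeth [CGG] obtained bilinear forms on the KZ images of standard modules. These methods give neither the constant nor the signs, and to our knowledge both problems have remained open for complex groups.

Our approach has a parallel in Cherednik's treatment of the difference case [C]. There the Gaussians are split off from the reproducing kernel, and a Mehta-type product reappears as the normalization of that kernel (Sections 5 and 7 of [C]). The constant is identified by showing that its ratio to the expected product cannot vary. Our construction does not need an integral. The reproducing kernel exists for every complex group [DO], and so does the Hermitian Gaussian $e^{-|z|^2}$. We multiply them and go to infinity along the diagonal. For real groups and trivial coefficients, Rösler and de Jeu [RJ] showed that this limit recovers the Mehta integral.

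The main new step is Key Lemma 3.2. It says that, for all parameters, a joint eigenfunction of the Dunkl operators is determined by its leading asymptotic coefficient. The reason is that Dunkl operators are bounded perturbations of derivatives in the Fock space. Several other ideas are borrowed: eigenvector functors from [BE, GJ], the de Rham complex from [DJO, DO], evaluation from zeros and growth as in [E1], and wall crossing for signatures from [V].

We do not construct an integral representation of the contravariant form. Simple modules with proper support are killed by the KZ functor, and our results say nothing about their unitarity.

## 1. Main results

Let $V=\mathbf C^n$ with the product $\langle z,w\rangle=\sum z_i\bar w_i$. Let $W\subset U(V)$ be a finite complex reflection group and $S$ its set of reflections. For $s\in S$ choose a unit vector $v_s$ normal to the mirror, and put
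$$\alpha_s=\langle\,\cdot\,,v_s\rangle,\qquad \lambda_s=\det(s)^{-1}.$$
The complement $V^\circ$ of the mirrors consists of the points with trivial stabilizer. We write $d_m$ for the dimension of the space of homogeneous polynomials of degree $m$ on $V$.

A *parameter* is a conjugation invariant function $c:S\to\mathbf C$. It is *real* if $c_{s^{-1}}=\bar c_s$. The central element $\Omega=\sum_s c_s s$ acts in an irreducible representation $\sigma$ by a scalar $\omega_\sigma$, which is real for real $c$.

Fix an irreducible representation $\tau$, with character $\chi_\tau$ and invariant Hermitian product $(\ ,\ )$. The *standard module* $\Delta=\Delta_c(\tau)$ consists of the polynomial maps $V\to\tau$. The group acts by $(gf)(z)=\tau(g)f(g^{-1}z)$, and $x_i$ is multiplication by $z_i$. The Dunkl operators are
$$y_if=\partial_if-\sum_{s}c_s\,\frac{\overline{v_{s,i}}}{\alpha_s}\,\bigl(\tau(s)f-sf\bigr).\tag{1.1}$$
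Let $J$ be the maximal proper submodule and $L_c(\tau)=\Delta/J$.

For real $c$ the product $(\ ,\ )$ extends uniquely to a *contravariant form* $\beta_c$ on $\Delta$. This is a $W$-invariant Hermitian form, linear in the first argument, for which $x_i$ is adjoint to $y_i$. It is polynomial in $c$ and its radical is $J$. The module $L_c(\tau)$ is *unitary* if $\beta_c\ge0$.

The KZ connection on $V^\circ\times\tau$ is
$$d-\Theta,\qquad \Theta=\sum_s c_s\,\tau(s)\,\frac{d\alpha_s}{\alpha_s}.$$
Its monodromy is $KZ(\Delta)$. The connection of [GGOR] differs from ours by the scalar form $\sum c_s\,d\alpha_s/\alpha_s$, whose monodromy is unitary for real $c$.

Call $c$ *nonresonant* if $\omega_\tau-\omega_\sigma\notin\{1,2,\dots\}$ for all $\sigma$. For such $c$ there is a unique $\operatorname{End}\tau$-valued function $E(z,w)$, entire in $z$ and $\bar w$, with
$$y_iE=\bar w_iE,\qquad E(0,w)=1 .$$
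For real $c$ it is the reproducing kernel of $\beta_c$.

**Theorem 1.1.** *Let $w\in V^\circ$. For nonresonant $c$ the limit*
$$K_c(w)^{-1}=\lim_{r\to+\infty}r^{-\omega_\tau}e^{-r|w|^2}E(rw,w)\tag{1.2}$$
*exists and is invertible. The matrix $K_c(w)$ extends to an entire function of $c$, and for every $c$*
$$\ker K_c(w)=\{u(w):u\in J\}.$$
*For real $c$ it is Hermitian, $W$-equivariant and flat:*
$$dK_c+K_c\Theta+\Theta^*K_c=0 .$$

Thus, for real $c$, the matrix $K_c$ defines a nondegenerate braid invariant Hermitian form on $KZ(L_c(\tau))$, with a canonical normalization.

Let $N$ be the exponent of $W$. For $j\ge1$ we introduce the integers
$$n_j(\sigma)=\frac{\dim\sigma}{|W|}\sum_{g\in W}\chi_\tau(g)\operatorname{tr}_V(g^{-j})\,\overline{\chi_\sigma(g)} .$$
So $n_j(\sigma)$ is the dimension of the $\sigma$-isotypic part of the virtual representation $\tau\otimes\psi^jV^*$, where $\psi^j$ is the Adams operation. It depends only on $j$ modulo $N$.

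**Macdonald–Mehta Theorem 1.2.** *For all $c$ and all $w\in V^\circ$,*
$$\det K_c(w)=\frac1{\mathcal M_\tau(c)}\prod_{s}|\alpha_s(w)|^{-2c_s\chi_\tau(s)},\tag{1.3}$$
$$\mathcal M_\tau(c)=N^{-\omega_\tau\dim\tau}\prod_{j=1}^N\prod_\sigma\left(\frac{\Gamma\bigl((j+\omega_\sigma-\omega_\tau)/N\bigr)}{\Gamma(j/N)}\right)^{n_j(\sigma)}.\tag{1.4}$$

Suppose that $W$ is real, $\tau$ is trivial and $c=-k$ with $k\ge0$. By [RJ], the constant defined by (1.3) is then the Mehta integral
$$(2\pi)^{-n/2}\int_{\mathbf R^n}\prod_s|\alpha_s(x)|^{2k_s}e^{-|x|^2/2}\,dx .$$
So (1.4) contains its evaluation for unequal parameters, in a form that needs no classification. We will not use this identification.

**Theorem 1.3.** *Let $c$ be real. Let $p_m$ and $q_m$ be the numbers of positive and negative squares of $\beta_c$ in degree $m$. Let $p$ and $q$ be those of $K_c(w)$. Then*
$$\lim_{m\to\infty}p_m/d_m=p,\qquad \lim_{m\to\infty}q_m/d_m=q .$$
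*In particular, if $L_c(\tau)$ is unitary, then $KZ(L_c(\tau))$ is zero or carries a positive definite invariant form.*

On the way we show that the KZ functor matches the Jantzen filtrations of $\beta_c$ and $K_c$ (Proposition 5.1). The theorems also give two explicit tests. The module $\Delta_c(\tau)$ is irreducible if and only if $1/\mathcal M_\tau(c)\ne0$. If $L_c(\tau)$ is unitary, then $1/\mathcal M_\tau(c)\ge0$.

## 2. Standard modules

The $y_i$ commute with each other. Together with the $x_i$ and $W$ they satisfy the relations of the rational Cherednik algebra $H_c$, the main one being
$$[y_j,x_k]=\delta_{jk}-\sum_sc_s(1-\lambda_s)\,\overline{v_{s,j}}\,v_{s,k}\,s .\tag{2.1}$$
By (1.1), on the homogeneous component $\Delta_m$ we have
$$\sum_i x_iy_i=m-\omega_\tau+\Omega .\tag{2.2}$$
So $\mathbf h=\sum x_iy_i-\Omega$ acts there by $m-\omega_\tau$, and all submodules are graded.

We use two facts from [GGOR].

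(a) The module $\Delta_c(\tau)$ has finite length. The composition factors of $J$ are of the form $L_c(\sigma)$, with $\omega_\tau-\omega_\sigma$ a positive integer.

(b) An $H_c$-module finitely generated over $\mathbf C[x]$ restricts to a vector bundle with flat connection on $V^\circ$.

From now on a *module* means a subquotient $X=\bigoplus X_m$ of a standard module. Put
$$X(z)=X\Big/\sum_i(x_i-z_i)X,$$
and write $u(z)$ for the image of $u\in X$. By (b), for $z\in V^\circ$ the functor $X\mapsto X(z)$ is exact, and
$$\dim X(z)=\operatorname{rk}X=\lim_{m\to\infty}\dim X_m/d_m .\tag{2.3}$$
For $w\in V^\circ$ we also introduce the space of formal eigenvectors
$$\mathcal E_w(X)=\Bigl\{f=\sum f_m\in\prod_mX_m:\ y_if=\bar w_if\ \text{ for all } i\Bigr\}.$$

**Proposition 2.1.** *The functor $\mathcal E_w$ is exact, and $\dim\mathcal E_w(X)=\operatorname{rk}X$.*

*Proof.* The graded dual $X^\vee$ is a module over the opposite algebra. That algebra is a Cherednik algebra for $V^*$, with the roles of $x$ and $y$ exchanged.

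For large $m$ the operator (2.2) is invertible on $X_m$, so the $y_i$ have no common kernel there. Dualizing, we see that $X^\vee$ is finitely generated over $\mathbf C[y]$.

The space $\mathcal E_w(X)$ is dual to the fiber of $X^\vee$ at $\langle\,\cdot\,,w\rangle\in V^*$, a point with trivial stabilizer. It remains to apply (b) and (2.3) to $X^\vee$. ∎

## 3. Eigenvectors and the Gaussian

Let $X$ be a subquotient of $\Delta_c(\tau)$ and let $f\in\mathcal E_w(X)$. Then $gf\in\mathcal E_{gw}(X)$ for $g\in W$. Given $z\in V$, put
$$U_m=\bigl((gf_m)(z)\bigr)_{g\in W},\qquad u(r)=\sum_m r^{m-\omega_\tau}U_m\quad(r>0).$$
Let $\Lambda$ be the diagonal matrix with entries $\Lambda_g=\langle z,gw\rangle$. Let $\Omega$ act on such vectors by $(\Omega u)_g=\sum_sc_su_{sg}$. This operator is normal, its eigenvalues are the $\omega_\sigma$, and its diagonal entries vanish.

Applying (2.2) to $gf$ gives
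$$(m-\omega_\tau+\Omega)\,U_m=\Lambda U_{m-1}.\tag{3.1}$$
Hence the series converges for all $r>0$, and
$$u'=(\Lambda-\Omega/r)\,u .\tag{3.2}$$
For $X=\Delta$ the convergence is locally uniform in $z$. So $f$ is an entire function, and $u_g(r)=r^{-\omega_\tau}\tau(g)f(rg^{-1}z)$.

The next lemma is a quantitative case of Levinson's asymptotic theorem.

**Lemma 3.1.** *Suppose that $\operatorname{Re}(\Lambda_1-\Lambda_g)\ge\delta>0$ for $g\ne1$, and that $\|\Omega\|\le R$ with $R\ge1$. For a solution of (3.2) write $e^{-r\Lambda_1}u=(a,b)$, where $a$ is the component $g=1$. Put $r_0=2R^2/\delta$, and let $\mu$ be a bound for the norm of $(a,b)$ at $r_0$.*

*(i) As $r\to\infty$, $(a,b)$ tends to a limit $(a_\infty,0)$, at a rate depending only on $R,\delta,\mu$. Moreover $|a_\infty|\le4\mu$.*

*(ii) If $a_\infty=0$, then $|a|+|b|\le6\mu\,e^{-\delta(r-r_0)/2}$ for $r\ge r_0$.*

*Proof.* For $r\ge r_0$ we have $R/r\le\delta/2$. Therefore, almost everywhere,
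$$|a'|\le\frac Rr|b|,\qquad |b|'\le-\frac\delta2|b|+\frac Rr|a| .\tag{3.3}$$
Put $\Phi_\pm=|a|\pm\frac{2R}{\delta r}|b|$. Differentiating and using (3.3), we get
$$\Phi_+'\le\frac{r_0}{r^2}\Phi_+,\qquad \Phi_-'\ge-\frac{r_0}{r^2}|a|+\frac{2R}{\delta r^2}|b|\ge-\frac{r_0}{r^2}\Phi_- .$$
The first inequality gives $|a|\le e\,\Phi_+(r_0)\le4\mu$. Then (3.3) gives $b=O(1/r)$ and $a'=O(1/r^2)$, which proves (i).

By the second inequality, $e^{-r_0/r}\Phi_-$ is nondecreasing. Its limit is $|a_\infty|$. If this limit is zero, then $|a|\le\frac{2R}{\delta r}|b|\le|b|$. Hence $|b|'\le(-\delta/2+r_0/r^2)|b|$, and (ii) follows. ∎

The lemma applies when $z$ lies in the cone
$$\mathcal C_w=\{z:\ \operatorname{Re}\langle z,w\rangle>\operatorname{Re}\langle z,gw\rangle\ \text{ for all } g\ne1\}.$$
This cone is open and convex. It contains $w$ and is contained in $V^\circ$. For $z\in\mathcal C_w$ we define
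$$A_zf=\lim_{r\to\infty}e^{-r\langle z,w\rangle}\sum_mr^{m-\omega_\tau}f_m(z)\ \in X(z),\qquad A=A_w .$$
The sum is $(r^{\mathbf h}f)(z)$, so $A_z$ commutes with module homomorphisms.

Let $X=\Delta$, and regard $\phi_g=e^{-r\langle z,w\rangle}u_g(r)$ as a function of $z$. The equations $y_if=\bar w_if$ read
$$d\phi_1=\Theta\phi_1-\sum_sc_s\phi_s\,\frac{d\alpha_s}{\alpha_s}.$$
By Lemma 3.1(i), $\phi_1\to A_zf$ and $\phi_s\to0$ locally uniformly on $\mathcal C_w$. So $A_zf$ is holomorphic in $z$, and
$$d(A_zf)=\Theta\,A_zf .\tag{3.4}$$

**Key Lemma 3.2.** *For every $c$, every module $X$ and every $w\in V^\circ$, the map $A:\mathcal E_w(X)\to X(w)$ is an isomorphism.*

*Proof.* The main point is injectivity for $X=\Delta$. Suppose that $f\ne0$ and $Af=0$. By (3.4), $A_zf=0$ on all of $\mathcal C_w$. We derive two incompatible estimates for $f_m$.

*Upper bound.* In the unit sphere choose a compact neighbourhood $Z\subset\mathcal C_w$ of $w/|w|$. For $z\in Z$, Lemma 3.1(ii) bounds all components $u_g$, with a uniform $\delta$. Thus
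$$|f(rz)|\le Cr^Ce^{(|w|-\delta/2)r}\qquad(z\in WZ,\ r\ge1).$$
For unit vectors $z\notin WZ$ we have $\max_g\operatorname{Re}\langle z,gw\rangle\le|w|-\varepsilon$ with a fixed $\varepsilon>0$. For them, Gronwall's inequality applied to (3.2) gives $|f(rz)|\le Cr^Ce^{(|w|-\varepsilon)r}$. Altogether,
$$|f(z)|\le Ce^{\theta|z|}\quad\text{on }V,\qquad\text{for some }\ 0<\theta<|w| .$$
By Cauchy's inequality, $|f_m|\le C(e\theta/m)^m$ on the unit sphere.

We now use the Fock norm, in which the monomials are orthogonal and $\|z^\nu\|^2=\nu!$. In degree $m$ its square is $(m+n-1)!/(n-1)!$ times the mean square over the unit sphere. Therefore
$$\|f_m\|\le C\,m^{n/2}\,\theta^m/\sqrt{m!}\qquad(m\ge1).\tag{3.5}$$

*Lower bound.* A derivative in a unit direction has norm at most $\sqrt m$ in degree $m$. A divided difference $p\mapsto\bigl(p(z)-p(s^{-1}z)\bigr)/\alpha_s$ has norm at most $2$. Indeed, take orthonormal coordinates with $\alpha_s=z_1$. Then it sends $z^\nu$ to $(1-\lambda_s^{\nu_1})z^\nu/z_1$, and these images are orthogonal.

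So the operator $y=\sum w_iy_i/|w|$ has norm at most $\sqrt m+C$ in degree $m$. Since $yf_m=|w|f_{m-1}$, we get
$$\|f_m\|\ge\frac{|w|}{\sqrt m+C}\,\|f_{m-1}\| .$$
Starting from a nonzero component of $f$, this gives, for large $m$ and some $C'>0$,
$$\|f_m\|\ge C'\,|w|^m\,e^{-2C\sqrt m}/\sqrt{m!}\,.$$
This contradicts (3.5), because $\theta<|w|$.

Thus $A$ is injective for $\Delta$, and hence for its submodules. By (2.3) and Proposition 2.1, it is bijective for all of them. Both functors are exact, so $A$ is bijective for all subquotients. ∎

## 4. Hermitian forms

For arbitrary $c$ we define $K_c(w)\in\operatorname{End}\tau$ by
$$K_c(w)\,Af=f(0),\qquad f\in\mathcal E_w(\Delta).\tag{4.1}$$
This is clearly $W$-equivariant in $w$. We will check that it has the properties stated in Theorem 1.1.

*The kernel.* The lowest nonzero component of an eigenvector is killed by all $y_i$. In $L_c(\tau)$ such a vector has degree zero. So $f(0)=0$ if and only if the image of $f$ in $\mathcal E_w(L_c(\tau))$ vanishes, that is, if and only if $f\in\mathcal E_w(J)$. By the Key Lemma, $\ker K_c(w)=J(w)$.

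*The limit.* Let $c$ be nonresonant. Then $J=0$ by (a), so $f\mapsto f(0)$ is bijective. Its inverse is $v\mapsto E(\cdot,w)v$, and (4.1) becomes (1.2). The function $E$ is computed by (3.1) with $z$ arbitrary and $U_0=(\tau(g))_g$. Hence it is entire in $z$ and $\bar w$, and holomorphic in nonresonant $c$.

*Dependence on $c$.* Let $c(t)$ be a holomorphic arc, nonresonant for $t\ne0$. Call a family $f_t\in\mathcal E_w(\Delta_{c(t)})$ *holomorphic* if all its homogeneous components are holomorphic near $t=0$. For such a family $Af_t$ is holomorphic, by (3.1) and the uniformity in Lemma 3.1(i).

**Lemma 4.1.** *If $v(t)\in\tau$ is holomorphic, then so is $f_t=A^{-1}v(t)$.*

*Proof.* Only finitely many steps of (3.1) are singular at $t=0$. So $E(\cdot,w)$ becomes holomorphic after multiplication by a power of $t$. Hence $K_{c(t)}(w)^{\pm1}$ are meromorphic. For $t\ne0$ we have
$$f_t=E(\cdot,w)\,K_{c(t)}(w)\,v(t),$$
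so this family has a pole of finite order $a\ge0$.

If $a>0$, the value of $t^af_t$ at $t=0$ is a nonzero element of $\mathcal E_w(\Delta_{c(0)})$. Its image under $A$ is $\lim t^av(t)=0$, contrary to the Key Lemma. So $a=0$. The value at $t=0$ is then mapped by $A$ to $v(0)$. ∎

Choose a basis of the parameter space such that no basis vector is annihilated by any nonzero linear form $\omega_\tau-\omega_\sigma$. By Lemma 4.1 and (4.1), $K_c(w)$ is holomorphic in each coordinate separately. It is entire by Hartogs' theorem.

*Real parameters.* Let $c$ be real, and let $\beta$ be any contravariant form on a module $X$. Distinct degrees are orthogonal, so $\beta(u,f)$ makes sense for $u\in X$ and $f\in\mathcal E_w(X)$. We have
$$\beta(x_iu,f)=\beta(u,y_if)=w_i\,\beta(u,f).$$
Thus $\beta(u,f)$ depends only on $u(w)$. By the Key Lemma there is a unique sesquilinear form $K_\beta$ on $X(w)$ with
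$$K_\beta\bigl(u(w),Af\bigr)=\beta(u,f).\tag{4.2}$$
This construction commutes with pull-back along module homomorphisms.

**Proposition 4.2.** *The form $K_\beta$ is Hermitian. It is nondegenerate if $\beta$ is nondegenerate, and nonnegative if $\beta$ is nonnegative.*

*Proof.* Let $f'\in\mathcal E_w(X)$. Take $u=f'_m$ in (4.2) and sum over $m$ as in the definition of $Af'$. We obtain
$$K_\beta(Af',Af)=\lim_{r\to\infty}e^{-r|w|^2}\sum_mr^{m-\omega_\tau}\beta(f'_m,f_m).$$
Since $\omega_\tau$ is real, this proves the first and last claims. If $K_\beta(\cdot,Af)=0$, then $\beta(\cdot,f)=0$ by (4.2). This proves the second. ∎

For $X=\Delta$ and $\beta=\beta_c$, taking $u$ constant identifies $K_\beta$ with $K_c(w)$:
$$\beta_c(u,f)=\bigl(u(w),K_c(w)Af\bigr).\tag{4.3}$$
So $K_c(w)$ is Hermitian, and it is nonnegative whenever $L_c(\tau)$ is unitary.

*Flatness.* First let $c$ be real and nonresonant. Put $B(z,w)=A_zE(\cdot,w)$. Near the diagonal it is holomorphic in $z$ and antiholomorphic in $w$, and $B(w,w)=K_c(w)^{-1}$. By (3.4),
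$$\partial K_c=-K_c\Theta .$$
Taking adjoints gives $\bar\partial K_c=-\Theta^*K_c$. So $K_c$ is invariant under parallel transport. This property passes to all real $c$ by continuity. Theorem 1.1 is proved.

## 5. Jantzen filtrations

We recall some linear algebra. Let $\beta_t$ be an analytic family of Hermitian forms on a finite dimensional space $Q$, with $t$ real, nondegenerate for $t\neq0$. Let $Q^j$ consist of the values $u_0$ of analytic families $u_t$ with $\beta_t(u_t,\cdot)=O(t^j)$. The limit of $t^{-j}\beta_t$ on such families is a form $\beta^{(j)}$ on $Q^j$, with radical $Q^{j+1}$. For small $\varepsilon>0$,
$$\operatorname{ord}_{t=0}\det\beta_t=\sum_{j\ge1}\dim Q^j,\qquad \operatorname{sgn}\beta_{\pm\varepsilon}=\sum_{j\ge0}(\pm1)^j\operatorname{sgn}\beta^{(j)} .\tag{5.1}$$
Here $\operatorname{sgn}$ is the number of positive squares minus the number of negative squares.

Let $c(t)$ be an analytic arc of real parameters, nonresonant for $t\ne0$. Applying this construction to $\beta_{c(t)}$ in each degree gives submodules $\Delta^j\subset\Delta_{c(0)}(\tau)$ with contravariant forms $\beta^{(j)}$. Here $\Delta^1=J$. Applying it to $K_t=K_{c(t)}(w)$ gives subspaces $\tau^j\subset\tau$ with forms $K^{(j)}$.

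**Proposition 5.1.** *For all $j$ we have $\Delta^j(w)=\tau^j$ and $K_{\beta^{(j)}}=K^{(j)}$. In particular, $\Delta^j=0$ for large $j$.*

*Proof.* Let $v(t)\in\tau$ be analytic. The family $f_t=A^{-1}v(t)$ is analytic by Lemma 4.1. By (4.3), for every polynomial $u$,
$$\beta_{c(t)}(u,f_t)=\bigl(u(w),K_tv(t)\bigr).\tag{5.2}$$

Suppose that $K_tv(t)=O(t^j)$. Then (5.2) shows that every component of $f_0$ lies in $\Delta^j$. So $v(0)=Af_0\in\Delta^j(w)$.

Conversely, suppose that $\beta_{c(t)}(u_t,\cdot)=O(t^j)$. Taking all constant $v$ in (5.2), we get $K_tu_t(w)=O(t^j)$. So $u_0(w)\in\tau^j$.

When both conditions hold, divide (5.2), with $u=u_t$, by $t^j$ and let $t\to0$. This gives
$$\beta^{(j)}(u_0,f_0)=K^{(j)}\bigl(u_0(w),Af_0\bigr),$$
which is the defining relation (4.2). Finally, $\tau^j=0$ for large $j$, and a submodule of $\Delta$ of rank zero vanishes. ∎

*Proof of Theorem 1.3.* Call a module $X$ with a nondegenerate contravariant form $\beta$ *good* if
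$$\operatorname{sgn}(\beta|X_m)/d_m\ \longrightarrow\ \operatorname{sgn}K_\beta .$$
This property does not change if the grading is shifted or the form is multiplied by a nonzero real number. The form on a simple module is unique up to such a factor, so we may speak of good simple modules. By Theorem 1.1 and (2.3), $(p_m+q_m)/d_m\to p+q$. It therefore suffices to show that every $L_c(\tau)$ is good.

First, *$X$ is good if all its composition factors are good.* We use induction on the length. Let $Y\subset X$ be a simple submodule. By (4.2), the subspaces $Y(w)$ and $Y^\perp(w)$ are orthogonal under $K_\beta$. By (2.3), their dimensions add up to $\dim X(w)$, so each is the full orthogonal of the other.

If $\beta|Y\ne0$, then $X=Y\oplus Y^\perp$, and both signatures are additive. Otherwise $Y$ and $Y(w)$ are isotropic. Passing from $X$ to $Y^\perp/Y$ then changes neither signature. This proves the claim.

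Now move along the segment $tc$, $0\le t\le1$. Only finitely many of its points are resonant for some $\tau$. At $t=0$ the form $\beta$ is the Fock product and $K=1$, so all standard modules are good. Between resonant points all the forms are nondegenerate, so their signatures are constant.

Let $t_0$ be resonant, and suppose that all standard modules are good just below $t_0$. Apply (5.1) at $t_0$, both to $\beta$ in each degree and to $K$. By Proposition 5.1, the two formulas match layer by layer.

The layer $\Delta^0/\Delta^1$ is $L_{t_0c}(\tau)$. By (a), the other layers have composition factors $L_{t_0c}(\sigma)$ with $\omega_\sigma<\omega_\tau$. Using the lower sign in (5.1) and induction on $\omega_\tau$, we find that every $L_{t_0c}(\tau)$ is good. Hence all layers are good. The upper sign in (5.1) then shows that all standard modules are good just above $t_0$. After finitely many steps we reach $t=1$. ∎

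## 6. Mehta constant

We first compute the Gram determinant $G_m(c)$ of $\beta_c$ on $\Delta_m$, normalized by $G_m(0)=1$. The formula is a direct consequence of the de Rham complex of [DJO, DO], and we do not claim it as new.

**Proposition 6.1.** *For real nonresonant $c$,*
$$G_m(c)=\prod_{j=1}^m\prod_\sigma\Bigl(1+\frac{\omega_\sigma-\omega_\tau}{j}\Bigr)^{n_j(\sigma)\,d_{m-j}} .\tag{6.1}$$

*Proof.* Fix $m\ge1$ and put $F^i=\Delta_{m-i}\otimes\bigwedge^iV^*$. Give it the product of $\beta_c$ and the standard form. Let $\epsilon_k$ be exterior multiplication by $dz_k$, and $\iota_k$ the adjoint contraction. The operators
$$\partial=\sum_k x_k\otimes\iota_k,\qquad D=\sum_k y_k\otimes\epsilon_k$$
are adjoint to each other and commute with $W$. The complex $(F,\partial)$ is an exact Koszul complex, independent of $c$.

A reflection $s$ acts on $\bigwedge V^*$ by $1-(1-\lambda_s)\sum_{j,k}\overline{v_{s,j}}\,v_{s,k}\,\epsilon_j\iota_k$. So (2.1) and (2.2) give
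$$\square:=D\partial+\partial D=m-\omega_\tau+\Omega ,$$
where $\Omega$ acts diagonally on $F^i$. This operator is invertible.

Let $Z^i=\ker\partial\subset F^i$. For $\zeta\in Z^{i-1}$, the vector $\eta=D\square^{-1}\zeta$ satisfies $\partial\eta=\zeta$ and is orthogonal to $Z^i$. For two such vectors,
$$\beta_c(\eta,\eta')=\beta_c(\zeta,\square^{-1}\zeta').$$
Take a basis of $F^i$ consisting of a basis of $Z^i$ and fixed lifts of a basis of $Z^{i-1}$. Replacing the lifts by the vectors $\eta$ is a unitriangular change. Therefore
$$\operatorname{Gram}(F^i)=\operatorname{Gram}(Z^i)\,\operatorname{Gram}(Z^{i-1})\big/\det(\square|Z^{i-1}).$$
In the alternating product the Gram determinants of the $Z^i$ cancel. Up to a factor independent of $c$, this leaves
$$\prod_iG_{m-i}^{(-1)^i\binom ni}=\prod_i\det(\square|Z^i)^{(-1)^i}.\tag{6.2}$$

In the representation ring, $\sum(-1)^iZ^i=\sum(-1)^{i-1}iF^i$. The trace of $g$ on the latter is $\chi_\tau(g)$ times the coefficient of $\xi^m$ in
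$$-\xi\frac{d}{d\xi}\log\det\nolimits_{V^*}(1-\xi g).$$
So $\sum(-1)^iZ^i=\tau\otimes\psi^mV^*$. The right side of (6.2) is thus $\prod_\sigma(m+\omega_\sigma-\omega_\tau)^{n_m(\sigma)}$. Normalize at $c=0$ and invert (6.2) using $\sum d_m\xi^m=(1-\xi)^{-n}$. This gives (6.1). ∎

*Proof of Theorem 1.2.* By (1.2), $K_c(\rho w)=\rho^{-2\omega_\tau}K_c(w)$ for $\rho>0$. Also $\sum c_s\chi_\tau(s)=\omega_\tau\dim\tau$. So we may assume $|w|=1$. Fix a real parameter $c^0$, put $c=tc^0$ with $t\in\mathbf C$, and consider
$$F(t)=\mathcal M_\tau(tc^0)\,\det K_{tc^0}(w).$$

*Zeros.* The determinant can vanish only at resonant values of $t$, and these are real. At such a point, (5.1), Proposition 5.1 and (2.3) give
$$\operatorname{ord}\det K=\sum_{j\ge1}\operatorname{rk}\Delta^j=\lim_{m\to\infty}\frac{\operatorname{ord}G_m}{d_m}.$$
Only finitely many factors in (6.1) vanish at this point, and $d_{m-j}/d_m\to1$. So the limit equals
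$$\sum_{j\ge1}\sum_\sigma n_j(\sigma)\operatorname{ord}(j+\omega_\sigma-\omega_\tau).$$
Since $n_j$ has period $N$, this is the order of $1/\mathcal M_\tau$. Thus $F$ is entire and has no zeros.

*Growth.* The points $t$ where some $\omega_\sigma-\omega_\tau$ is a nonzero integer lie in finitely many real arithmetic progressions. So there are circles $|t|=\rho$, with $\rho\to\infty$, that stay a fixed distance away from them. On these circles
$$|j+\omega_\sigma-\omega_\tau|\ge\varepsilon\qquad(j\ge1),$$
with a fixed $0<\varepsilon\le1$. By the Stirling and reflection formulas, $\bigl|\log|\mathcal M_\tau|\bigr|\le C\rho\log\rho$ there.

Choose a positive integer $R=O(\rho)$ with $R\ge\|\Omega\|+|\omega_\tau|$ on the circle. Since $\Omega$ is normal, the norm of $(m-\omega_\tau+\Omega)^{-1}$ is at most $1/\varepsilon$ for $m\le R$, and at most $1/(m-R)$ for $m>R$. Apply (3.1) to $E$ with $z=w$, where $\|\Lambda\|=1$. We get
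$$|u(r)|\le C\,\varepsilon^{-R}(R+1)\,r^{2R}e^{r}\qquad(r\ge1).$$
Lemma 3.1(i), with $r_0=2R^2/\delta$, now gives $\log\|K_c(w)^{-1}\|\le C\rho\log\rho$. Hence $\log|1/F|\le C\rho\log\rho$ on the circles. By the Borel–Carathéodory inequality, $\log F$ is an affine function of $t$. Since $F(0)=1$, it remains to compute its derivative.

*First order.* Put $a(r)=e^{-r}E(rw,w)$ and
$$\mu_s=1-\langle w,sw\rangle=(1-\lambda_s)|\alpha_s(w)|^2 .$$
Then $\operatorname{Re}\mu_s>0$. At $c=0$ we have $E(z,w)=e^{\langle z,w\rangle}$. So, to first order in $c$, equation (3.2) reads
$$r\,a'(r)=\sum_sc_s\tau(s)\,(1-e^{-r\mu_s}),\qquad a(0)=1 .$$
With Euler's constant $\gamma$,
$$\int_0^r(1-e^{-x\mu_s})\frac{dx}{x}=\log r+\gamma+\log\mu_s+o(1).$$
The limit (1.2) is uniform near $c=0$, so it may be differentiated in $c$. This gives
$$\log\det K_c(w)=-\sum_sc_s\chi_\tau(s)\bigl(\gamma+\log(1-\lambda_s)+2\log|\alpha_s(w)|\bigr)+O(|c|^2).\tag{6.3}$$

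On the other side, taking the trace of $\Omega-\omega_\tau$ on $\tau\otimes\psi^jV^*$ yields
$$\sum_\sigma n_j(\sigma)(\omega_\sigma-\omega_\tau)=\sum_sc_s\chi_\tau(s)(\lambda_s^j-1).$$
Gauss's formulas for $\Psi=\Gamma'/\Gamma$ state that, for $\lambda^N=1$ and $\lambda\ne1$,
$$\sum_{j=1}^N\Psi(j/N)=-N(\gamma+\log N),\qquad \sum_{j=1}^N\Psi(j/N)\lambda^j=N\log(1-\lambda).$$
Substituting them in the logarithm of (1.4), we find that the terms with $\log N$ cancel:
$$\log\mathcal M_\tau(c)=\sum_sc_s\chi_\tau(s)\bigl(\gamma+\log(1-\lambda_s)\bigr)+O(|c|^2).\tag{6.4}$$

Adding (6.3) and (6.4), we conclude that
$$\log F=-2\sum_sc_s\chi_\tau(s)\log|\alpha_s(w)| .$$
This is (1.3) for all real $c$. The general case follows by analytic continuation. ∎

We finish with three examples. Write $(a)_k=\Gamma(a+k)/\Gamma(a)$.

For $W=S_3$, trivial $\tau$ and $c=-k$, the duplication and triplication formulas turn (1.4) into Mehta's value
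$$2^{-3k}\,\frac{\Gamma(1+2k)\,\Gamma(1+3k)}{\Gamma(1+k)^2}.$$
The power of $2$ appears because our roots have length one.

For $W$ of type $B_2$ and $\tau=V$, with parameters $c_1,c_2$, we obtain
$$\det K_c=\cos\pi(c_1+c_2)\,\cos\pi(c_1-c_2).$$
The same product of cosines occurs in Dunkl's matrix weight [D2].

Finally, let $W=G_4$, the smallest exceptional complex group, and let $\tau$ be trivial. Take a reflection $s$ with $\lambda_s=\zeta=e^{2\pi i/3}$, and put
$$3k_j=c_s(\zeta^j-1)+c_{s^2}(\zeta^{2j}-1)\qquad(j=1,2).$$
Let $\chi_j$ be the linear character with $\chi_j(s)=\zeta^j$. Let $\sigma_{jl}$ be the two-dimensional representation in which $s$ has eigenvalues $\zeta^j,\zeta^l$, and $\sigma_3$ the three-dimensional one. Here $N=12$ and $\omega_\tau=-4(k_1+k_2)$. The differences $\omega_\sigma-\omega_\tau$ are as follows.

| $\sigma$ | $\chi_j\ (j=1,2)$ | $\sigma_{0j}\ (j=1,2)$ | $\sigma_{12}$ | $\sigma_3$ |
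|---|---|---|---|---|
| $\omega_\sigma-\omega_\tau$ | $12k_j$ | $6k_j$ | $6(k_1+k_2)$ | $4(k_1+k_2)$ |

The virtual representations $\psi^jV^*$, for $j=1,\dots,12$, are
$$\sigma_{01},\quad \sigma_3-\chi_1,\quad \sigma_{01}+\sigma_{02}-\sigma_{12},\quad \chi_0+\chi_1,\quad \sigma_{02},\quad \sigma_3+\chi_0-\chi_1-\chi_2,$$
$$\sigma_{01},\quad \chi_0+\chi_2,\quad \sigma_{01}+\sigma_{02}-\sigma_{12},\quad \sigma_3-\chi_2,\quad \sigma_{02},\quad 2\chi_0 .$$
Formula (1.4) becomes
$$\mathcal M_\tau=192^{\,k_1+k_2}\,\bigl(\tfrac16\bigr)_{k_1}\bigl(\tfrac13\bigr)_{k_1}\bigl(\tfrac12\bigr)_{k_1}\,\bigl(\tfrac12\bigr)_{k_2}\bigl(\tfrac23\bigr)_{k_2}\bigl(\tfrac56\bigr)_{k_2}\,\bigl(\tfrac12\bigr)_{k_1+k_2}.$$
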